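\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Span}{span}

\title{Deviation spectra for iterated Birkhoff sums and nilpotent covers of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study iterated Birkhoff sums
\[
\sum_{0\le j_1<\dots<j_k<n} f_1(T^{j_1}x)\cdots f_k(T^{j_k}x)\;,
\]
where $T$ is the interval exchange given by a typical direction on an arbitrary translation surface of genus at least two. For step functions, these sums describe a long orbit in the nilpotent quotients of the fundamental group, and the case $k=1$ is Zorich's deviation theorem. We find all the growth exponents, with multiplicities, for every $k$: they are the maximal sums of consecutive terms in strings of Kontsevich--Zorich exponents. We deduce the diffusion rate of every nilpotent cover and a deviation theorem for smooth observables. We also show that the area swept out by a wind-tree trajectory grows with exponent $4/3$.
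\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

The winding of long orbits around a translation surface is a central theme of Teichm\"uller dynamics. Zorich~\cite{Zor97,Zor99} discovered that the homology class of an orbit obeys a finite list of power laws, governed by the Lyapunov exponents of the Kontsevich--Zorich cocycle~\cite{Kon}. Forni~\cite{For} extended this to smooth observables, and Bufetov~\cite{Buf} obtained limit theorems. By work of Delecroix, Hubert and Leli\`evre~\cite{DHL} and of Chaika and Eskin~\cite{CE}, the power laws hold on every surface in almost every direction, and they give the diffusion rates of abelian covers; see also~\cite{Bar}. This theory is abelian throughout. In this paper we solve the corresponding problem for the \emph{homotopy} class of the orbit, in every nilpotent quotient of the fundamental group.

Let $M$ be a compact connected translation surface of genus $g\ge2$ with set of cone points $\Sigma$, and let $d=2g+|\Sigma|-1$. List the $2g$ Kontsevich--Zorich exponents of the $\mathrm{SL}(2,\R)$-orbit closure of $M$, together with $|\Sigma|-1$ zeros, as
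\[
1=\lambda_1\ge\dots\ge\lambda_d=-1\;,\qquad \lambda_{d+1-i}=-\lambda_i\;.
\]
In a direction without saddle connections, the return map of the flow to a \emph{section} $I$ (a standard transversal, see Section~\ref{sec:surf}) is an exchange $T\colon I\to I$ of $d$ intervals. The $d$ return loops freely generate $F=\pi_1(M\setminus\Sigma)$. Let $w(x,n)\in F$ be the orbit of $x$ up to its $n$-th return, closed up along $I$. Given $f_1,\dots,f_k\colon I\to\R$, set
\begin{equation}\label{eq:S}
S_n(f_1,\dots,f_k)(x)=\sum_{0\le j_1<\dots<j_k<n} f_1(T^{j_1}x)\cdots f_k(T^{j_k}x)\;.
\end{equation}

A function $P\colon F\to\R$ is a \emph{polynomial} of degree at most $k$ if its linear extension to $\R[F]$ vanishes on the $(k+1)$-st power of the augmentation ideal. Equivalently~\cite{Chen}, $P$ is a homotopy invariant iterated integral of length at most $k$. The quantities $P(w(x,n))$ are exactly the linear combinations of constants and of sums~\eqref{eq:S} of order at most $k$ in which each $f_j$ is a \emph{step function}, that is, constant on the exchanged intervals. Our goal is to compute their \emph{growth exponents}, where for a sequence $c_n$ we put
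\[
\gr c_n=\lim_{n\to\infty}\frac{\log(1+\max_{j\le n}|c_j|)}{\log n}\;.
\]
Existence of the limit is part of every assertion about $\gr$.

The papers cited above deal with $k=1$. Nilpotent quotients have been studied for general systems in connection with leading terms, of law of large numbers type; see Benardete and Mitchell~\cite{BM}, Cantrell~\cite{Can} and Mac Lean~\cite{ML}. To our knowledge, the deviation exponents had not been determined for any $k\ge2$, even for Heisenberg covers of a generic surface. (Ghazouani and Martin-Baillon~\cite{GM} raise the question of a nonabelian deviation theory for $\mathrm{SL}(2,\R)$-valued cocycles. We do not treat that group.) Three difficulties arise once $k\ge2$.

\begin{itemize}
\item[(1)] Renormalisation now acts by automorphisms of a free group. An Oseledets basis of homology has to be lifted to the group algebra in a way that respects products. We do this in Proposition~\ref{prop:X}.

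\item[(2)] The two short ends of an orbit segment multiply its long middle part, so they cannot be discarded as errors. As a result, the growth exponent of $P$ depends on $x$, and it can exceed the Lyapunov exponent of $P$ under renormalisation.

\item[(3)] Lower bounds for $k=1$ use the fact that the return loops to a small section span homology. To span the group algebra one needs products of these loops, and most products are not orbit segments. Proposition~\ref{prop:span} shows that the products which do occur are enough.
\end{itemize}

We now state the results. They hold for every $M$, for all directions in a set of full Lebesgue measure depending only on $M$, and for every section.

For a word $u=i_1\cdots i_m$ in the letters $1,\dots,d$, let $|u|=m$ and $\lambda(u)=\lambda_{i_1}+\dots+\lambda_{i_m}$. Allowing the empty block, which has $\lambda=0$, define
\begin{align*}
\Lambda(u)&=\max\{\lambda(v): v \text{ is a block of consecutive letters of } u\}\;,\\
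\Lambda_0(u)&=\max\{\lambda(v): v \text{ is an initial block of } u\}\;.
\end{align*}

\begin{thm}\label{thm:spec}
Let $k\ge1$, and consider the space of polynomials on $F$ of degree at most $k$.
\begin{enumerate}[label=(\alph*)]
\item There is a basis $(P_u)_{|u|\le k}$ such that each nonzero $P=\sum c_uP_u$ satisfies
\[
\gr P(w(x,n))\le\max\{\Lambda(u):c_u\ne0\}\qquad\text{for all } x\in I\;,
\]
with equality for almost every $x$.
\item For every $x\in I$ there is a basis $(P^x_u)_{|u|\le k}$ such that each nonzero $P=\sum c_uP^x_u$ satisfies
\[
\gr P(w(x,n))=\max\{\Lambda_0(u):c_u\ne0\}\;.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
The negative exponents produce no growth when $k=1$, but they contribute for larger $k$. For $\lambda_j>0$, the string $(1,-\lambda_j,1)$ gives the exponent $2-\lambda_j$ in~(a). The string $(-\lambda_j,1)$ gives $1$ in~(a) and $1-\lambda_j$ in~(b).
\end{rmk}

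\begin{thm}\label{thm:cover}
Let $\rho\colon F\to\Gamma$ be a homomorphism onto a nilpotent group of class $c$, with word length $|\cdot|_\Gamma$. Then the diffusion rate $\gr|\rho(w(x,n))|_\Gamma$ exists for every $x\in I$ and does not depend on $x$. It equals $0$ or $\lambda_i/j$ for some $1\le i\le d$ and $1\le j\le c$.
\end{thm}

The exact value is given in Theorem~\ref{thm:rate}. For unbranched covers of $M$ it is also the diffusion rate in the flat metric. Denominators $j>1$ do occur (Example~\ref{ex:heis}). Virtually nilpotent deck groups are handled by first replacing $M$ with a finite cover.

Call a function \emph{piecewise $C^r$} if it extends to a $C^r$ function on the closure of each exchanged interval.

\begin{thm}\label{thm:smooth}
Let $f_1,\dots,f_k$ be piecewise $C^\infty$. For every $x\in I$, the growth exponent of $S_n(f_1,\dots,f_k)(x)$ exists. It equals $\lambda(u)-m$ for some word $u$ with $|u|\le k$ and some integer $m\ge0$.
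\end{thm}

For each $k$ this leaves finitely many possible values, and for $k=1$ these are the exponents of Zorich and Forni.

The three theorems come from a single abstract result, Theorem~\ref{thm:main}. Roughly, it says the following.
\begin{quote}
Suppose that return times to small sections are balanced up to subexponential factors, and that homology has an Oseledets basis. Then the truncated group algebra of $F$ is graded by the numbers $\lambda(u)$. A bounded change of variables removes from $w(x,n)$ all components of negative weight, and bounds the component of weight $\theta$ by $n^{\theta+o(1)}$. The resulting upper bounds for polynomials are sharp along every orbit.
\end{quote}

Section~\ref{sec:setup} gives the hypotheses and the precise statement. Upper bounds are proved in Section~\ref{sec:upper} and lower bounds in Section~\ref{sec:lower}. Section~\ref{sec:nil} draws the consequences for nilpotent groups and smooth observables. In Section~\ref{sec:surf} we check the hypotheses for translation surfaces, which completes the proofs of the theorems above. The application to the wind-tree model is Corollary~\ref{cor:wind}.

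\paragraph{Notation}
We write $a_t\preceq b_t$ if for every $\eps>0$ there is $C_\eps$ with $a_t\le C_\eps e^{\eps t}b_t$ for all $t\ge0$. In Section~\ref{sec:upper} and Proposition~\ref{prop:span}, the constants are uniform over points of $I$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

\section{Setup and result}
\label{sec:setup}

\subsection{Interval exchanges and inducing}

Let $T$ be an exchange of $d\ge2$ left-closed, right-open subintervals $I_a$, $a\in\cA$, of $I=[0,\ell)$. We assume Keane's condition, so all forward orbits are dense. Let $F$ be the free group on $\cA$, and let $w(x,n)=a_0\cdots a_{n-1}$ where $T^jx\in I_{a_j}$. Write $[\gamma]\in H=\R^{\cA}$ for the abelianisation of $\gamma\in F$. We regard elements of $H^*$ both as homomorphisms $F\to\R$ and as step functions.

Rauzy--Veech induction~\cite{Vee,Yoc} produces a decreasing sequence of intervals with left endpoint $0$. On each of them, the first return map is an exchange of $d$ pieces satisfying Keane's condition. Until they return, the points of one piece have the same itinerary under each earlier induced map. The $d$ return words form a free basis of $F$, because each step multiplies one of them by another.

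Choose a nested sequence $I=I^0\supset I^1\supset\cdots$ of these intervals, with repetitions allowed. Denote the pieces of $I^t$ by $I^t_a$ and their return words by $r_{t,a}$. Thus the length $|r_{t,a}|$ is the return time. Our hypotheses are as follows.

\begin{enumerate}[label=(H\arabic*)]
\item We have $e^t\preceq|r_{t,a}|$ for all $a$. There are integers $n_t\preceq e^t$ such that every orbit segment of length $n_t$ meets every piece $I^t_a$.
\item There are numbers $1\ge\lambda_1\ge\dots\ge\lambda_d\ge-1$ with sum zero, and a basis $e_1,\dots,e_d$ of $H$ with dual basis $\varphi_1,\dots,\varphi_d$, such that $|\varphi_i(r_{t,a})|\preceq e^{\lambda_it}$.
\item For every nontrivial homomorphism $\chi\colon F\to\Z/2$, the map $(x,j)\mapsto(Tx,j+\chi(w(x,1)))$ is ergodic on $I\times\Z/2$.
\end{enumerate}

Under (H1), we have $|r_{t,a}|\le n_t$ and $n_t|I^t_a|\ge|I|=\sum_b|r_{t,b}|\,|I^t_b|$. Hence
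\begin{equation}\label{eq:len}
|I^t|\preceq e^{-t}\preceq|I^t_a|\;.
\end{equation}
Moreover, an orbit segment of length $\preceq e^t$ visits $I^t$ only $\preceq1$ times. In particular, $r_{t+1,a}$ is a product of $\preceq1$ words $r_{t,b}$.

Under (H2), the matrix $\bigl(e^{-\lambda_it}\varphi_i(r_{t,a})\bigr)_{i,a}$ has entries of size $\preceq1$. The absolute value of its determinant is a positive constant. By Cramer's rule,
\begin{equation}\label{eq:inv}
e^{\lambda_it}e_i=\sum_a c_{t,i,a}[r_{t,a}]\qquad\text{with } |c_{t,i,a}|\preceq1\;.
\end{equation}

\subsection{The truncated group algebra}

Fix $k\ge1$. Let $A$ be the quotient of $\R[F]$ by the $(k+1)$-st power of the augmentation ideal, and let $J\subset A$ be the image of that ideal. Polynomials of degree at most $k$ are the linear functionals on $A$.

By the Magnus expansion~\cite[Chapter~5]{MKS}, the monomials $(b_1-1)\cdots(b_m-1)$ with $b_j\in\cA$ and $0\le m\le k$ form a basis of $A$, and elements of $F$ have integer coordinates in this basis. Expanding $w(x,n)=\prod_j(1+(a_j-1))$ shows that its coordinates are the sums $S_n(1_{I_{b_1}},\dots,1_{I_{b_m}})(x)$.

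Identify $J/J^2$ with $H$ by $\gamma-1\mapsto[\gamma]$. Let $X_i\in J$ be any lifts of the $e_i$. Then the monomials $X_u=X_{i_1}\cdots X_{i_m}$, $|u|\le k$, form another basis of $A$. We write $y=\sum_uy_uX_u$ and define the subalgebras
\[
A_-=\Span\{X_u:\lambda(u)<0\}\;,\qquad A_+=\Span\{X_u:\lambda(u)\ge0\}\;.
\]
Since $A_-$ is nilpotent, $1+A_-$ is a group.

\subsection{Main abstract result}

\begin{thm}\label{thm:main}
Assume (H1) and (H2). There are lifts $X_1,\dots,X_d$ and a bounded measurable map $\beta\colon I\to1+A_-$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The cocycle $U(x,n)=\beta(x)^{-1}w(x,n)\beta(T^nx)$ takes values in $A_+$, and
\[
\sup_{x\in I}\,\max_{n\le e^t}|U(x,n)_u|\preceq e^{\lambda(u)t}\;.
\]
\item For every nonzero $P\in A^*$ and every $x\in I$,
\[
\gr P(w(x,n))=\max\{\lambda(u):P(\beta(x)X_uA)\ne0\}\;.
\]
\item If (H3) also holds, then for every nonzero $P\in A^*$ and almost every $x\in I$,
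\[
\gr P(w(x,n))=\max\{\lambda(u):P(AX_uA)\ne0\}\;.
\]
\end{enumerate}
\end{thm}

Hypotheses (H1) and (H2) are in force throughout Sections~\ref{sec:upper} to~\ref{sec:nil}.

\section{Renormalisation in the group algebra}
\label{sec:upper}

Here we construct $X_i$ and $\beta$ and prove Theorem~\ref{thm:main}(a). We proceed one degree at a time, as for nonstationary normal forms~\cite{GK}. Each step uses the following scalar form of the correction procedure of Marmi, Moussa and Yoccoz~\cite{MMY}.

\begin{lemma}\label{lem:corr}
Suppose that $|c_{t+1}-c_t|\preceq e^{\mu t}$. Set $c=\lim c_t$ if $\mu<0$, and $c=0$ if $\mu\ge0$. Then $|c_t-c|\preceq e^{\mu t}$. If the assumption is uniform in a parameter and $c_0$ is bounded, then the conclusion is uniform and $c$ is bounded.
\end{lemma}

\begin{proof}
Sum the increments over $[t,\infty)$ if $\mu<0$, and over $[0,t)$ if $\mu\ge0$.
\end{proof}

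Given lifts $X_i$, define
\[
\|y\|_t=\sum_ue^{-\lambda(u)t}|y_u|\;.
\]
These norms are submultiplicative, and $\|y\|_{t+1}\asymp\|y\|_t$. Call a family $y_t\in A$ \emph{tame} if $\|y_t\|_t\preceq1$. This definition and the next lemma apply equally in each quotient $A/J^m$.

\begin{lemma}\label{lem:prod}
A product of $N_t\preceq1$ uniformly tame elements of $1+J$ is tame, and so is its inverse.
\end{lemma}

\begin{proof}
Since $J^{k+1}=0$, the expansion of $\prod_j(1+z_j)$ has at most $(1+N_t)^k$ nonzero terms. Each is a product of at most $k$ of the $z_j$. For the inverse, use $(1+z)^{-1}=\sum_{i\le k}(-z)^i$.
\end{proof}

\begin{prop}\label{prop:X}
The lifts $X_i$ can be chosen so that the families $r_{t,a}$ are tame.
\end{prop}

\begin{proof}
By (H2), these families are tame modulo $J^2$ for any lifts. Suppose that they are tame modulo $J^m$, where $2\le m\le k$. We work modulo $J^{m+1}$.

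Let $y_{(1)}\in H$ denote the degree one part of $y$. For a linear map $Z\colon H\to J^m/J^{m+1}$, set $\Psi_Z(y)=y+Zy_{(1)}$. This is the algebra automorphism sending $X_i$ to $X_i+Ze_i$, and its inverse is $\Psi_{-Z}$.

Write $r_{t,a}=s_{t,a}+z_{t,a}$, where $z_{t,a}$ is the part of degree $m$. By assumption, $s_{t,a}$ is tame. The classes $[r_{t,a}]$ form a basis of $H$, so we may define $Z_t$ by $Z_t[r_{t,a}]=z_{t,a}$. Then for any $Z$,
\begin{equation}\label{eq:Psi}
\Psi_Z^{-1}(r_{t,a})=s_{t,a}+(Z_t-Z)[r_{t,a}]\;.
\end{equation}
In particular, $\Psi_{Z_t}^{-1}(r_{t,a})$ is tame. Since $r_{t+1,a}$ is a product of $\preceq1$ words $r_{t,b}$, Lemma~\ref{lem:prod} shows that $\Psi_{Z_t}^{-1}(r_{t+1,a})$ is tame. By~\eqref{eq:Psi}, so is $(Z_{t+1}-Z_t)[r_{t+1,a}]$. Now~\eqref{eq:inv} gives
\[
\bigl|(Z_{t+1}e_i-Z_te_i)_u\bigr|\preceq e^{(\lambda(u)-\lambda_i)t}\;,\qquad |u|=m\;.
\]
Lemma~\ref{lem:corr} provides $Z$ with $|(Z_te_i-Ze_i)_u|\preceq e^{(\lambda(u)-\lambda_i)t}$. By (H2) and~\eqref{eq:Psi}, the family $\Psi_Z^{-1}(r_{t,a})$ is tame.

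Replace $X_i$ by $X_i+\sum_{|u|=m}(Ze_i)_uX_u$. The new coordinates of $y$ are the old coordinates of $\Psi_Z^{-1}(y)$. Hence $r_{t,a}$ is now tame modulo $J^{m+1}$, completing the induction.
\end{proof}

We fix these lifts from now on. Let $p_t(x)=w(x,n)$, where $n\ge0$ is least such that $T^nx\in I^t$. Note that $p_0(x)=1$ and $|p_t(x)|\le n_t$.

\begin{prop}\label{prop:beta}
There is a bounded measurable map $\beta\colon I\to1+A_-$ such that $\beta(x)^{-1}p_t(x)$ is tame, uniformly in $x$.
\end{prop}

\begin{proof}
Suppose that $\beta$ has been chosen so that $y_t=\beta(x)^{-1}p_t(x)$ is tame modulo $J^m$. For $m=1$, take $\beta=1$.

We have $p_{t+1}(x)=p_t(x)q_t$, where $q_t$ is a product of $\preceq1$ words $r_{t,a}$ and is therefore tame. The degree $m$ part of $y_{t+1}-y_t=y_t(q_t-1)$ involves only coordinates of $y_t$ of degree less than $m$. Hence
\[
|(y_{t+1}-y_t)_u|\preceq e^{\lambda(u)t}\;,\qquad |u|=m\;.
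\]
By Lemma~\ref{lem:corr}, $|(y_t)_u-c_u(x)|\preceq e^{\lambda(u)t}$ for bounded measurable functions $c_u$ which vanish when $\lambda(u)\ge0$. Replacing $\beta$ by $\beta\cdot(1+\sum_{|u|=m}c_uX_u)$ makes $y_t$ tame modulo $J^{m+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $n\le e^t$. Follow $x$ until its first visit to $I^t$ at a time at least $n$. This gives $w(x,n)p_t(T^nx)=p_t(x)\gamma$, where $\gamma$ is a product, possibly empty, of $\preceq1$ words $r_{t,a}$. Therefore
\[
U(x,n)=\bigl(\beta(x)^{-1}p_t(x)\bigr)\,\gamma\,\bigl(\beta(T^nx)^{-1}p_t(T^nx)\bigr)^{-1}\;.
\]
All three factors are uniformly tame, which is the stated estimate. Letting $t\to\infty$ with $x$ and $n$ fixed shows that $U(x,n)_u=0$ when $\lambda(u)<0$.
\end{proof}

\section{Lower bounds}
\label{sec:lower}

\subsection{Orbit segments span the group algebra}

For $y\in I^t$, let $w_t(y,j)\in F$ be the word read by $y$ up to its $j$-th return to $I^t$, with $w_t(y,0)=1$. The next result rests on the fact that return words generate $F$. (See~\cite{Ber} for this property in a wider class of subshifts.)

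\begin{prop}\label{prop:span}
There are integers $N_t\preceq1$ such that, for every $t\ge0$ and $y\in I^t$, the elements $w_t(y,j)$, $0\le j\le N_t$, span $A$. Moreover, every tame family $z_t$ can be written as
\[
z_t=\sum_{j\le N_t}c_jw_t(y,j)\qquad\text{with }\sum_j|c_j|\preceq1\;.
\]
\end{prop}

\begin{proof}
Let $W_t(y,N)=\Span\{w_t(y,j):0\le j\le N\}$. We claim that, given $N_t\preceq1$, there is $N'_t\preceq1$ such that for all $t$ and all $y\in I^t$,
\begin{equation}\label{eq:claim}
W_t(y,N'_t)=A\qquad\text{or}\qquad\dim W_t(y,N'_t)>\dim W_t(0,N_t)\;.
\end{equation}
The first assertion follows on applying the claim $\dim A$ times, starting from $N_t=0$.

To prove the claim, let $s'\ge t$ be least such that $|r_{s',a}|\ge N_tn_t$ for all $a$. Let $s\ge s'$ be least such that $I^s$ lies in the leftmost piece of $I^{s'}$. By (H1) and~\eqref{eq:len}, $e^s\preceq e^t$. The points of that piece make at least $N_t$ returns to $I^t$ by the time they return to $I^{s'}$, all with the same itinerary. Hence
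\begin{equation}\label{eq:same}
w_t(y',j)=w_t(0,j)\qquad\text{for } y'\in I^s,\ 0\le j\le N_t\;.
\end{equation}

Consider the orbit of $y\in I^t$ up to time $2n_s$. It makes at most $N''_t\preceq1$ returns to $I^t$. Set $N'_t=N_t+N''_t$, $V=W_t(0,N_t)$ and $W=W_t(y,N'_t)$. Let $\gamma_0,\gamma_1,\dots$ be the words read by $y$ up to its successive visits to $I^s$ during this time. By~\eqref{eq:same}, $\gamma_iV\subset W$ for all $i$.

If $\dim W\le\dim V$, then $\gamma_iV=W$ for all $i$, and so $\gamma_i^{-1}\gamma_{i+1}V=V$. By (H1), every $r_{s,a}$ occurs among the words $\gamma_i^{-1}\gamma_{i+1}$. Since the $r_{s,a}$ generate $F$, the space $V$ is a left ideal. It contains $1$, so $V=W=A$. This proves~\eqref{eq:claim}.

For the second assertion, select a basis of $A$ from the elements $w_t(y,j)$, $j\le N_t$. These have integer Magnus coordinates. Hence the absolute value of their determinant in the basis $X_u$ is bounded below independently of $t$ and $y$. Since $\sum_{|u|\le k}\lambda(u)=0$, the matrix $\bigl(e^{-\lambda(u)t}w_t(y,j)_u\bigr)$ has the same determinant. Its entries have size $\preceq1$ by Lemma~\ref{lem:prod} and Proposition~\ref{prop:X}. Cramer's rule completes the proof.
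\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\theta$ be the stated maximum. The empty word is admissible in it, so $\theta\ge0$. We have
\[
P(w(x,n))=\sum_uU(x,n)_u\,P\bigl(\beta(x)X_u\beta(T^nx)^{-1}\bigr)\;,
\]
and the terms with $\lambda(u)>\theta$ vanish. By part~(a), $\max_{n\le e^t}|P(w(x,n))|\preceq e^{\theta t}$.

For the lower bound, let $u$ attain the maximum. By Proposition~\ref{prop:span} with $t=0$, the words $w(0,m)$ span $A$. Hence there is $m$ such that $\omega=w(0,m)$ satisfies $P(\beta(x)X_u\omega)\ne0$. For large $t$, the itinerary of every point of $I^t$ begins with $\omega$. Let $y$ be the point where the orbit of $x$ first enters $I^t$. Then
\[
p_t(x)\,w_t(y,j)\,\omega=w(x,m_{t,j})\;,\qquad\max_{j\le N_t}m_{t,j}\preceq e^t\;.
\]
The family $z_t=\bigl(\beta(x)^{-1}p_t(x)\bigr)^{-1}e^{\theta t}X_u$ is tame. Expand it as in Proposition~\ref{prop:span}, multiply by $p_t(x)$ on the left and by $\omega$ on the right, and apply $P$. The result is
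\[
e^{\theta t}P(\beta(x)X_u\omega)=\sum_{j\le N_t}c_jP(w(x,m_{t,j}))\;,\qquad\sum_j|c_j|\preceq1\;.
\]
Thus $\max_j|P(w(x,m_{t,j}))|\ge e^{\theta t-o(t)}$. Given $\eps>0$ and large $n$, the choice $t=\lfloor(1-\eps)\log n\rfloor$ ensures that all $m_{t,j}\le n$. Letting $\eps\to0$ gives the lower bound.
\end{proof}

\subsection{Typical starting points}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $\theta$ be the stated maximum. Let $R$ be the right ideal generated by the $X_u$ with $\lambda(u)\ge\theta$, and set $R(x)=\beta(x)R$. Then $P(AR)\ne0$. By part~(b), it is enough to show that $P(R(x))\ne0$ for almost every $x$.

Since $A_+R\subset R$ and $U(x,1)\in A_+$ is invertible, $U(x,1)R=R$. Equivalently,
\begin{equation}\label{eq:R}
R(x)=w(x,1)R(Tx)\;.
\end{equation}
For a subspace $V\subset A$, let $E_V=\{x:R(x)\subset V\}$. Fix $V$ of least dimension such that $E_V$ has positive measure.

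By~\eqref{eq:R}, the set $\bigcup_{\gamma\in F}E_{\gamma V}$ is invariant. It has full measure, because (H3) implies that $T$ is ergodic. If $\gamma V\ne\gamma'V$, then $E_{\gamma V}\cap E_{\gamma'V}=E_{\gamma V\cap\gamma'V}$ is null by the choice of $V$. So for almost every $x$, exactly one translate $V(x)=\gamma V$ contains $R(x)$. By~\eqref{eq:R}, $V(x)=w(x,1)V(Tx)$.

Let $F_0=\{\gamma\in F:\gamma V=V\}$. Suppose that a nontrivial homomorphism $\chi\colon F\to\Z/2$ vanishes on $F_0$. Then we can define $h(x)=\chi(\gamma)$ where $V(x)=\gamma V$, and $h(x)=\chi(w(x,1))+h(Tx)$. The nonconstant function $j+h(x)$ is invariant under the map in (H3), a contradiction.

It follows that $F_0$ maps onto $(\Z/2)^{\cA}$, so $[F_0]$ spans $H=J/J^2$. Hence $F_0$ generates the algebra $A$, and $V$ is a left ideal. As $V$ contains some $\beta(x)R$, it contains $AR$. Moreover, $V(x)=V$ almost everywhere.

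Since $P(AR)\ne0$, the subspace $V\cap\ker P$ is strictly smaller than $V$. Therefore $E_{V\cap\ker P}$ is null, and $P(R(x))\ne0$ almost everywhere.
\end{proof}

\section{Results for nilpotent cocycles}
\label{sec:nil}

\subsection{Diffusion rates}

Let $\rho\colon F\to\Gamma$ be a homomorphism onto a nilpotent group of class at most $c$. The torsion subgroup of $\Gamma$ is finite and does not affect growth exponents, so we assume that $\Gamma$ is torsion-free. Take $k=c$. Let $B$ be the quotient of $\R[\Gamma]$ by the $(c+1)$-st power of its augmentation ideal, and let $K\subset B$ be the image of that ideal. Then $\rho$ induces a homomorphism $A\to B$.

When $\rho(X_i)\ne0$, define $j_i\in\{1,\dots,c\}$ by $\rho(X_i)\in K^{j_i}\setminus K^{j_i+1}$. Otherwise set $j_i=\infty$.

\begin{thm}\label{thm:rate}
For every $x\in I$,
\[
\gr|\rho(w(x,n))|_\Gamma=\max\{0,\lambda_1/j_1,\dots,\lambda_d/j_d\}\;.
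\]
\end{thm}

\begin{proof}
We use two classical facts. First, $\log\Gamma\subset K$ spans a copy of the real Malcev Lie algebra $\mathfrak g$ of $\Gamma$, and $\mathfrak g\cap K^j$ is the $j$-th term of its lower central series~\cite{Jen}, \cite[Appendix~A]{Qui}. Second, if $\|\cdot\|_{(j)}$ is a norm on $B/K^{j+1}$, then Guivarc'h's estimate for word length~\cite{Gui} reads
\[
1+|\gamma|_\Gamma\asymp1+\max_{1\le j\le c}\|\log\gamma\|_{(j)}^{1/j}\;.
\]
For $L\ge1$, the condition that $\|y\|_{(j)}=O(L^j)$ for all $j$ is preserved under sums and products of elements of $K$. Since $\exp$ and $\log$ are polynomials, we may replace $\log\gamma$ by $\gamma$ in the last display.

Apply Theorem~\ref{thm:main}(b) to the coordinates of the map $A\to B/K^{j+1}$. Its kernel is a two-sided ideal and $\beta(x)$ is invertible, so
\[
\gr\|\rho(w(x,n))\|_{(j)}=\theta_j\;,\qquad\text{where }\theta_j=\max\{\lambda(u):\rho(X_u)\notin K^{j+1}\}\;.
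\]
Hence the diffusion rate is $\max_j\theta_j/j$.

Let $\kappa$ be the maximum in the statement. Words of length at most one show that $\max_j\theta_j/j\ge\kappa$. Conversely, if $u=i_1\cdots i_m$ and $\rho(X_u)\notin K^{j+1}$, then $j_{i_1}+\dots+j_{i_m}\le j$. Since $\lambda_{i_l}\le\kappa j_{i_l}$ for each $l$, we obtain $\lambda(u)\le\kappa j$.
\end{proof}

\subsection{Smooth observables}

Let $G$ be a piecewise $C^\infty$ map from $I$ to the upper unitriangular $N\times N$ matrices, and set $G(x,n)=G(x)G(Tx)\cdots G(T^{n-1}x)$. Let $b_1,\dots,b_N$ be the standard column vectors, and define
\[
\mathcal E_N=\{\lambda(u)-m:|u|\le N-1,\ m=0,1,2,\dots\}\;.
\]

\begin{thm}\label{thm:G}
For every $x\in I$ and every row vector $v$,
\begin{enumerate}[label=(\alph*)]
\item $\gr|vG(x,n)|$ exists and lies in $\mathcal E_N$;
\item $\gr\bigl(vG(x,n)b_N\bigr)$ exists and lies in $\mathcal E_N$.
\end{enumerate}
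\end{thm}

The first step is a variant of the solution of the cohomological equation in~\cite{MMY}. We include the short proof under our hypotheses.

\begin{lemma}\label{lem:coh}
Let $r\ge0$ and let $f$ be piecewise $C^{r+3}$. Then $f=q+h-h\circ T$, where $h\in C^r([0,\ell])$ and $q$ is a polynomial on each $I_a$.
\end{lemma}

\begin{proof}
For $y\in I^t_a$, write $\mathcal S_tf(y)=\sum_{j<|r_{t,a}|}f(T^jy)$. We first show:
\begin{quote}
$(*)$ If the oscillation of $\mathcal S_tf$ on each $I^t_a$ is $\preceq e^{\mu t}$, then there is a step function $\psi$ with $\|\mathcal S_t(f-\psi)\|_\infty\preceq e^{\mu t}$.
\end{quote}
Define $\psi_t\in H^*$ by letting $\psi_t(r_{t,a})$ be the value of $\mathcal S_tf$ at the left endpoint of $I^t_a$. Then $\|\mathcal S_t(f-\psi_t)\|_\infty\preceq e^{\mu t}$, and the same bound follows for $\mathcal S_{t+1}(f-\psi_t)$. Hence $|(\psi_{t+1}-\psi_t)(r_{t+1,a})|\preceq e^{\mu t}$. By~\eqref{eq:inv}, $|(\psi_{t+1}-\psi_t)(e_i)|\preceq e^{(\mu-\lambda_i)t}$. Lemma~\ref{lem:corr} gives $\psi$ with $|(\psi_t-\psi)(e_i)|\preceq e^{(\mu-\lambda_i)t}$, and $(*)$ follows from (H2).

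Now let $f$ be piecewise $C^2$. Since $|(\mathcal S_tf')'|\preceq e^t$ and $|I^t|\preceq e^{-t}$, we can apply $(*)$ to $f'$ with $\mu=0$, obtaining $\psi$. The function $f(x)-x\psi(x)$ has derivative $f'-\psi$, so $(*)$ applies to it with $\mu=-1$. Thus $f$ differs by a piecewise affine function from some $f_0$ with $\|\mathcal S_tf_0\|_\infty\preceq e^{-t}$.

Set $h_t(x)=\sum_{j<|p_t(x)|}f_0(T^jx)$. Then $\|h_{t+1}-h_t\|_\infty\preceq e^{-t}$, and
\[
f_0-h_t+h_t\circ T=1_{I^t}\,\mathcal S_tf_0\;.
\]
Hence $h_t$ converges uniformly to a bounded measurable function $h$ with $f_0=h-h\circ T$.

For $f$ as in the statement, apply this to $f^{(r+1)}$ and integrate $r+1$ times. Since $T$ is a translation on each $I_a$, the constants of integration are absorbed into $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:G}(a)]
Consider the substitution $G(x)\mapsto(1+h(x))^{-1}G(x)(1+h(Tx))$, where $h$ is supported on the $m$-th superdiagonal. It leaves the lower superdiagonals unchanged and adds $h\circ T-h$ to the $m$-th. Apply Lemma~\ref{lem:coh} for $m=1,\dots,N-1$ in turn, starting from regularity $C^{3N}$ and losing three derivatives each time. These substitutions change $v$, and otherwise alter $|vG(x,n)|$ by a bounded factor. We may therefore assume that on each $I_a$, the map $G$ is a matrix $G_a$ of polynomials of degree at most $D$.

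Let $\tau\in H^*$ be given by $Tx=x+\tau(a)$ on $I_a$. Let $V$ be the space of columns of polynomials $q=(q_1,\dots,q_N)$ with $\deg q_l\le(N-l)D$. Define a representation $\sigma$ of $F$ on $V$ by
\[
(\sigma(a)q)(y)=G_a(y)\,q(y+\tau(a))\;,\qquad a\in\cA\;.
\]
It is unitriangular in the monomial basis, so it factors through $A$ when $k=\dim V$. Also,
\[
vG(x,n)b_l=P_l(w(x,n))\;,\qquad\text{where }P_l(z)=v\cdot(\sigma(z)b_l)(x)\;.
\]
By Theorem~\ref{thm:main}(b), $\gr|vG(x,n)|$ exists and equals $\lambda(u)$ for some word $u$ with $\sigma(X_u)\ne0$.

It remains to show that such a word has at most $N-1$ letters $i$ with $\lambda_i>-1$. Let $V_l=\{q:q_j=0\text{ for }j>l\}$. On $V_l/V_{l-1}$, an element $\gamma\in F$ acts as translation by $\tau(\gamma)$. By Proposition~\ref{prop:span}, and since $X_i\in J$,
\[
e^{\lambda_it}X_i=\sum_jc_j\,(w_t(0,j)-1)\;,\qquad\sum_j|c_j|\preceq1\;.
\]
Here $|\tau(w_t(0,j))|\le|I^t|\preceq e^{-t}$. Thus $X_i$ acts on $V_l/V_{l-1}$ with norm $\preceq e^{-(1+\lambda_i)t}$. If $\lambda_i>-1$, then letting $t\to\infty$ gives $\sigma(X_i)V_l\subset V_{l-1}$ for all $l$. A product containing $N$ such factors vanishes.
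\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:G}(b)]
Let $W(y)=\Span\{G(y,m)b_N:m\ge0\}$, so that $G(y)W(Ty)\subset W(y)$. Let $\delta_l(y)$ be the dimension of $W(y)$ modulo $\Span\{b_1,\dots,b_l\}$, for $0\le l\le N$. Then $\delta_l(y)\ge\delta_l(Ty)$. The maps $G(\cdot,m)$ are right-continuous, so $\delta_l$ attains its maximum on an interval. Every forward orbit meets this interval, so $\delta_l$ is constant.

Consequently $G(y)W(Ty)=W(y)$. Moreover, the set $\Pi$ of positions at which a vector of $W(y)$ can have its last nonzero entry does not depend on $y$. Let $Q(y)$ be the matrix whose columns form a basis of $W(y)$ and whose rows indexed by $\Pi$ form the identity matrix. The last nonzero entry of its column $l\in\Pi$ is a $1$ in position $l$.

Choose $m_1,\dots,m_{|\Pi|}$ so that the vectors $G(y,m_i)b_N$ form a basis of $W(y)$ at $y=0$. On a small interval $[0,\eps]$ they remain a basis, and the columns of $Q(y)$ are combinations of them with smooth coefficients. Fix $t$ with $I^t\subset[0,\eps]$. For $y\in I^t$ with return time $n$, define $G'(y)$ by
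\[
G(y,n)Q(T^ny)=Q(y)G'(y)\;.
\]
The matrix $G(y,n)$ preserves the position and value of the last nonzero entry of a vector. Hence $G'$ is a piecewise $C^\infty$ unitriangular cocycle of size at most $N$ over the return map to $I^t$. That map satisfies (H1) and (H2) with the same exponents, so part~(a) applies to $G'$.

Let $\nu_0<\nu_1<\cdots$ be the times at which the orbit of $x$ lies in $I^t$. They have bounded gaps. With $y=T^{\nu_0}x$ and $v'=vG(x,\nu_0)Q(y)$, we have
\[
v'G'(y,j)=vG(x,\nu_j)Q(T^{\nu_j}x)\;.
\]
The entries of this row are bounded linear combinations of the numbers $vG(x,\nu_j+m_i)b_N$. Conversely, for $\nu_j\le n<\nu_{j+1}$, the vector $G(T^{\nu_j}x,n-\nu_j)b_N$ is a bounded element of $W(T^{\nu_j}x)$, so $|vG(x,n)b_N|\le C|v'G'(y,j)|$. Therefore the two sequences have the same growth exponent.
\end{proof}

\section{Results for translation surfaces}
\label{sec:surf}

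\subsection{Verification of the hypotheses}

Let $M$ be as in Section~\ref{sec:intro}, scaled to have unit area. Given a direction without saddle connections, rotate $M$ to make it vertical. A \emph{section} is a horizontal segment $I=[0,\ell)$ which meets $\Sigma$ exactly at its left endpoint, and whose right endpoint is joined to $\Sigma$ by a vertical segment missing the interior of $I$.

We recall the following from Veech's zippered rectangle construction~\cite{Vee,Yoc}.
\begin{itemize}
\item Sections exist. The return map, taken right-continuous, is an exchange of $d$ intervals satisfying Keane's condition. Its Rauzy--Veech intervals are again sections, and each step removes at most half of the length.
\item The surface $M\setminus\Sigma$ retracts onto the $d$ return loops. Their homology classes form a basis in which the small loops around points of $\Sigma$ have coordinates in $\{0,\pm1\}$.
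\item Each endpoint of an exchanged interval lies in $\Sigma$, or is joined to $\Sigma$ by a vertical segment that does not cross the interior of $I$.
\end{itemize}
Let $I^t$ be the first Rauzy--Veech interval of length at most $e^{-t}\ell$. Then $|I^t|\asymp e^{-t}$.

\begin{thm}\label{thm:hyp}
For almost every direction and every section, (H1)--(H3) hold with the exponents $\lambda_i$ of Section~\ref{sec:intro}.
\end{thm}

Let $g_t=\mathrm{diag}(e^t,e^{-t})$ be the Teichm\"uller flow. The orbit closure of $M$ is the support of an affine invariant probability measure $\nu$. We use the following results, each valid for almost every rotation of $M$.
\begin{enumerate}[label=(\roman*)]
\item For a given continuous compactly supported function $\phi$ on the stratum, $\frac1t\int_0^t\phi(g_sM)\,ds\to\int\phi\,d\nu$ \cite[Theorem~1.1]{CE}.
\item The space $H^1(M;\R)$ has an Oseledets flag along $g_tM$, whose growth rates and multiplicities are the Kontsevich--Zorich exponents of $\nu$ \cite[Theorem~1.2]{CE}.
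\item The vertical flow is uniquely ergodic on any given connected finite cover of $M$ branched over $\Sigma$ \cite{KMS}.
\end{enumerate}

\begin{lemma}\label{lem:geom}
For almost every rotation of $M$, there are $L_t\preceq e^t$ and $\delta_t$ with $1\preceq\delta_t$ such that the following hold for all real $t\ge0$.
\begin{enumerate}[label=(\alph*)]
\item In $M\setminus\Sigma$, every vertical segment of length $L_t$ meets every horizontal segment of length $e^{-t}$.
\item Let a path consist of horizontal and vertical segments of total lengths $h$ and $v$. If it has nonzero holonomy, and is closed or has both ends in $\Sigma$, then $e^th+e^{-t}v\ge\delta_t$.
\end{enumerate}
In addition, there are times $s(t)=t+o(t)$ such that $g_{s(t)}M$ stays in a compact set.
\end{lemma}

\begin{proof}
Fix a rotation $M_*$ of $M$ with no vertical or horizontal saddle connections, and a small rectangle in $M_*\setminus\Sigma$. Both foliations of $M_*$ are minimal, so there is $L$ such that every vertical or horizontal segment of length $L$ passes right through the rectangle. Hence any vertical and any horizontal segment of length $L$ cross at interior points.

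There is $\eta>0$ such that, on all surfaces near $M_*$, every vertical or horizontal segment of length $3L$ has its first or last third at distance at least $\eta$ from $\Sigma$. Otherwise a limit would produce a vertical or horizontal saddle connection on $M_*$. Segments of length $L$ at distance at least $\eta$ from $\Sigma$ form a compact family, and crossing at interior points is an open condition. Hence $M_*$ has a relatively compact neighbourhood $\cU$ in the stratum on which all vertical and horizontal segments of length $3L$ meet. On $\cU$, the lengths of paths as in~(b) are bounded below.

Apply (i) to a function $\phi\ge0$ supported in $\cU$ with $\phi(M_*)>0$. The limit is positive, so there are times $s(t)\ge t+\log(3L)$ with $s(t)=t+o(t)$ and $g_{s(t)}M\in\cU$. Then (a) holds with $L_t=3Le^{s(t)}$, and (b) holds with $\delta_t$ a constant multiple of $e^{-|s(t)-t|}$.
\end{proof}

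\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
\emph{Hypothesis (H1).} The loop $r_{t,a}$ has horizontal length $O(e^{-t})$ and vertical length $\asymp|r_{t,a}|$. Lemma~\ref{lem:geom}(b) at time $(1-\eps)t$ gives $|r_{t,a}|\ge e^{(1-2\eps)t}$ for large $t$. Hence $e^t\preceq|r_{t,a}|$.

By Lemma~\ref{lem:geom}(a), the vertical segments joining the endpoints of $I^t_a$ to $\Sigma$ have length $\preceq e^t$. Together with $I^t_a$ they form a path with ends in $\Sigma$ and nonzero holonomy. Lemma~\ref{lem:geom}(b) at time $(1+\eps)t$ gives $|I^t_a|\ge e^{-(1+2\eps)t}$ for large $t$. A second use of Lemma~\ref{lem:geom}(a) now provides $n_t$ for orbits avoiding $\Sigma$. The remaining orbits are covered by right-continuity.

\emph{Hypothesis (H2).} Take a basis $\varphi'_1,\dots,\varphi'_{2g}$ of $H^1(M;\R)$ adapted to the flag in (ii), with exponents $\mu_1,\dots,\mu_{2g}$. These sum to zero. On a compact subset of the stratum, $|\varphi(\gamma)|\le C\|\varphi\|\,\mathrm{length}(\gamma)$ for cohomology classes $\varphi$ and loops $\gamma$. The loop $r_{t,a}$ has length $\preceq1$ on $g_{s(t)}M$, so
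\begin{equation}\label{eq:phi}
|\varphi'_i(r_{t,a})|\preceq e^{\mu_it}\;.
\end{equation}
It remains to show that each $\psi\in H^*=H^1(M\setminus\Sigma;\R)$ is congruent modulo $H^1(M;\R)$ to some $\psi'$ with $|\psi'(r_{t,a})|\preceq1$. We can then complete the basis with $|\Sigma|-1$ classes of exponent zero.

The subspace $H^1(M;\R)$ is the annihilator of the small loops around $\Sigma$. The coordinates of these loops in the bases $[r_{t,a}]$ take finitely many values. Hence there are classes $\psi_t=\psi+\sum_ic_{t,i}\varphi'_i$ with $\psi_t(r_{t,a})=O(1)$, and it follows that
\[
\Bigl|\sum_i(c_{t+1,i}-c_{t,i})\,\varphi'_i(r_{t+1,a})\Bigr|\preceq1\;.
\]
Choose $2g$ of the loops $r_{t+1,a}$ that are independent in $H_1(M;\Z)$. The corresponding matrix $\bigl(e^{-\mu_it}\varphi'_i(r_{t+1,a})\bigr)$ has entries of size $\preceq1$, and its determinant is bounded away from zero by integrality. Therefore $|c_{t+1,i}-c_{t,i}|\preceq e^{-\mu_it}$. Lemma~\ref{lem:corr} gives $c_i$ with $|c_{t,i}-c_i|\preceq e^{-\mu_it}$. By~\eqref{eq:phi}, the class $\psi'=\psi+\sum_ic_i\varphi'_i$ has the required property.

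\emph{Hypothesis (H3).} Apply (iii) to the finitely many connected double covers of $M\setminus\Sigma$. The maps in (H3) are their return maps to the preimage of $I$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:spec}, \ref{thm:cover} and~\ref{thm:smooth}]
By Theorem~\ref{thm:hyp}, the results of Sections~\ref{sec:setup} to~\ref{sec:nil} apply.

Let $(P_u)$ be dual to $(X_u)$, and let $(P^x_u)$ be dual to $(\beta(x)X_u)$. The space $AX_vA$ is spanned by the $X_u$ such that $v$ is a block of $u$. The space $X_vA$ is spanned by the $X_u$ such that $v$ is an initial block of $u$. Thus Theorem~\ref{thm:spec} follows from Theorem~\ref{thm:main}(b,c).

Theorem~\ref{thm:cover} follows from Theorem~\ref{thm:rate}. For Theorem~\ref{thm:smooth}, let $G$ be the unitriangular matrix of size $N=k+1$ with $f_1,\dots,f_k$ on the first superdiagonal and zeros above it. The top right entry of $G(x,n)$ is $S_n(f_1,\dots,f_k)(x)$, so Theorem~\ref{thm:G}(b) applies.
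\end{proof}

\subsection{Heisenberg covers and the wind-tree model}

\begin{example}\label{ex:heis}
Let $M$ be a square-tiled surface of genus two with one cone point. Its exponents are $1,\frac13,-\frac13,-1$~\cite{Bai}. The symplectic complement of the tautological plane in $H^1(M;\R)$ is rational and carries the exponents $\pm\frac13$. A basis of its integer points defines a surjection $F\to\Z^2$, with diffusion rate $\frac13$.

Lift this to a surjection $\rho$ onto the discrete Heisenberg group. For every lift, $j_1\ge2$ and $j_2=1$, so by Theorem~\ref{thm:rate} the rate is $\frac12$ or $\frac13$. Let $z$ generate the centre, and consider the lifts $\rho_m(a)=\rho(a)z^m$, $a\in\cA$. Then $\rho_m(w(x,n))=\rho(w(x,n))z^{mn}$. Since $|z^n|_\Gamma\asymp n^{1/2}$, at most one $m$ gives the rate $\frac13$. All the others give $\frac12$, which is not a Lyapunov exponent of $M$.
\end{example}

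We end with the periodic wind-tree model. This is the billiard in the plane with a rectangular obstacle of size $a\times b$, with sides parallel to the axes, at each point of $\Z^2$. Its diffusion rate is $\frac23$~\cite{DHL}. The signed area swept out by a trajectory $q(s)$ is
\[
\mathrm{Area}(s)=\frac12\int_0^s\bigl(q(r)-q(0)\bigr)\wedge dq(r)\;.
\]

\begin{cor}\label{cor:wind}
For all $a,b\in(0,1)$, almost every direction, and every trajectory defined for all positive times,
\[
\lim_{s\to\infty}\frac{\log\max_{r\le s}|\mathrm{Area}(r)|}{\log s}=\frac43\;.
\]
\end{cor}

\begin{proof}
We use the following facts from~\cite[Sections~3 and~4]{DHL}. The billiard unfolds to a $\Z^2$-cover of a genus five surface $M$, given by a class $f\in H^1(M;\Z^2)$. At the $n$-th return to a section, the displacement is $f(w(x,n))+O(1)$. The two components of $f$ lie in different rank two summands of an invariant orthogonal splitting of the Hodge bundle, and each of these summands has exponents $\pm\frac23$.

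A nonzero integer class cannot decay along a recurrent Teichm\"uller orbit. Hence every nonzero real combination of the two components has exponent $\frac23$. In terms of our basis, $f(e_i)=0$ when $\lambda_i>\frac23$, and the vectors $f(e_i)$ with $\lambda_i=\frac23$ span $\R^2$.

Up to its $n$-th return, the trajectory has length $\asymp n$ and stays at bounded distance from the polygonal path with vertices $f(w(x,j))$. Their signed areas therefore differ by $O(n)$. The same holds at times between the $n$-th return and the next. The area of the polygonal path is
\[
P(w(x,n))=\frac12\sum_{i<j<n}f(a_i)\wedge f(a_j)\;,
\]
where $P$ is a polynomial of degree two with $P(X_iX_j)=\frac12f(e_i)\wedge f(e_j)$.

Apply Theorem~\ref{thm:main}(b) with $k=2$. Words of length at most one have $\lambda(u)\le1$. For words of length two, $\beta(x)X_uA=\R X_u$, and the largest $\lambda(u)$ with $P(X_u)\ne0$ is $\frac43$. Thus $\gr P(w(x,n))=\frac43$ for every $x$, and the error $O(n)$ is negligible.
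\end{proof}

\end{document}
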